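\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\title[Cells of spectral minimal partitions]{Uniform geometry and equidistribution of the cells of spectral minimal partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

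\begin{abstract}
We prove that the cells of spectral minimal partitions cannot degenerate as their number $k$ grows. In a convex or $C^{1,\mathrm{Dini}}$ domain of $\R^N$, every cell has diameter and inradius of order $k^{-1/N}$, is a John domain with a uniform constant, and has a bounded number of neighbours. The energy may be any $\ell^p$ norm of the first Dirichlet eigenvalues. This covers the problem of Caffarelli and Lin as well as the min-max problem of Helffer, Hoffmann-Ostenhof and Terracini.

The key step is a doubling inequality for the associated eigenfunctions, valid at all scales with a constant independent of $k$.

For the min-max problem we deduce that the cells are equidistributed down to their own size, with an error of surface order, and we obtain a Weyl-type law with remainder for the minimal energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper addresses two questions about the optimal way of dividing a domain $\Omega\subset\R^N$, $N\geq2$, into a large number $k$ of cells. The first is whether each single cell keeps a bounded shape as $k\to\infty$. The second is how evenly the cells are spread over $\Omega$. The cost of a partition $(D_1,\ldots,D_k)$ is the $\ell^p$ norm of the vector of first Dirichlet eigenvalues $\lambda_1(D_i)$, the most studied cases being the sum, $p=1$, and the maximum, $p=\infty$.

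For fixed $k$ the theory is well developed. Existence and regularity are due to Conti, Terracini and Verzini \cite{CTV}, Caffarelli and Lin \cite{CL}, Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT}, and Tavares and Terracini \cite{TT}; see the survey \cite{OV}. For large $k$ the guiding problem is the honeycomb conjecture, which predicts that regular hexagons are asymptotically optimal in the plane, see \cite{CL} for $p=1$ and \cite{BHV} for $p=\infty$. The available asymptotic results concern global quantities. For $p=1$, Geng and Lin \cite{GL} proved that the normalised minimal energy has a limit independent of the domain, and Cen \cite{Cen} recently found the rate of convergence in the plane. For $p=\infty$, B\'erard and Helffer \cite{BH} bounded the length of the interfaces from below. Such estimates leave room for cells with long tentacles, with narrow necks, or with very many neighbours. In work on the conjecture this difficulty has been bypassed by assuming that the cells are convex, as in \cite{BFVV}. As far as we know, it was open whether the cells have diameter $O(k^{-1/N})$, even when $\Omega$ is a square.

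We show that no such degeneration occurs, in any dimension and for any $p\in[1,\infty]$. According to Theorem~\ref{shape}, our main result, every cell lies between two concentric balls of radii comparable to $k^{-1/N}$ and is a John domain, with constants depending only on $\Omega$. In particular, all cells support the Sobolev--Poincar\'e inequality with one constant. For $p=\infty$, Theorem~\ref{equi} counts the cells meeting an arbitrary open set up to a boundary layer of the width of one cell, and gives the minimal energy with relative error $O(k^{-1/N})$. The value of the leading constant, which is the subject of the honeycomb conjecture, is not determined here.

The difficulty is best seen for $p=\infty$. The eigenfunctions of the cells fit together into a stationary map $U$ only after multiplication by Lagrange multipliers, whose size is unknown. A priori $U$ could behave like an ordinary eigenfunction with eigenvalue $\lambda$, whose doubling constant may be exponentially large in $\sqrt\lambda$, as happens at the centre of a disc. We prove in Theorem~\ref{doubling} that the doubling constant of $U$ is bounded independently of $k$. The reason is that minimality, through the second variation, prevents $U$ from being almost invariant in any direction. Its averaged stress tensor is therefore uniformly elliptic, besides being divergence free. Such a tensor defines an operator which is at once in divergence and in nondivergence form, and the Krylov--Safonov theory then excludes long cells.

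Several tools come from earlier work. The second variation of a partition under eigenvalue constraints was studied in \cite{BKS}. We use Almgren's frequency in the weighted form found in \cite{Zhu}. The chains along which a solution grows geometrically are like those used for nodal domains in \cite{LL}. Our large-scale doubling argument is akin to the one for adjoint solutions in \cite{FS}, and the passage from a parabolic Harnack inequality to a Poincar\'e inequality follows Kusuoka and Stroock, as in \cite{SC}.

Section~\ref{setting} contains the definitions and the first order optimality conditions. In Section~\ref{local} we describe the cells near a point where doubling is assumed. Section~\ref{second} shows that it holds everywhere. The shape of the cells is treated in Section~\ref{shapesec} and their distribution in Section~\ref{equisec}. An inequality for divergence free tensors is proved in the Appendix.

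\section{Setting and preliminary results}\label{setting}

We write $B_r(y)$ for an open ball and $B_r(E)$ for the open $r$-neighbourhood of a set $E$. Functions in $H^1_0$ are extended by zero. For a measure $\nu$ we set $\Var_\nu(f;E)=\min_c\int_E|f-c|^2\,d\nu$.

\begin{definition}\label{adm}
A bounded connected open set $\Omega$ with Lipschitz boundary is \emph{admissible} if there are $r_0>0$ and a nondecreasing $\omega:(0,r_0]\to[0,1]$, with $\int_0^{r_0}\omega(r)\,dr/r<\infty$, having the following property. For $y\in\overline\Omega$ and $0<r\leq r_0$ there is a vector $b$, $|b|\leq r\omega(r)$, such that
\[
x+s(y+b-x)\in\Omega\qquad\text{for all }x\in\Omega\cap B_r(y),\ 0\leq s\leq 1/2 .
\]
\end{definition}

\begin{remark}
Convex domains are admissible, with $b=0$. So are $C^{1,\mathrm{Dini}}$ domains. Indeed, if locally $\Omega=\{x_N>g(x')\}$ and $\nabla g$ has modulus of continuity $\omega$, one takes $b=r\omega(r)e_N$.
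\end{remark}

We fix an admissible $\Omega$. As it is Lipschitz, the following scale invariant properties hold for some $A\geq1$.
\begin{enumerate}
\item[(L1)] For $y\in\overline\Omega$ and $r\leq\diam\Omega$, the set $\Omega\cap B_r(y)$ contains a ball of radius $r/A$.
\item[(L2)] Any $x,x'\in\Omega$ at distance at least $t$ from $\partial\Omega$ are joined in $\Omega$ by a curve of length at most $A|x-x'|$ at distance at least $t/A$ from $\partial\Omega$.
\end{enumerate}

A \emph{$k$-partition} consists of $k$ disjoint nonempty connected open subsets $D_i$ of $\Omega$, its \emph{cells}. We put $\lambda_i=\lambda_1(D_i)$ and denote by $\phi_i$ the positive first eigenfunction, normalised in $L^2$. The partition is \emph{$p$-minimal}, $1\leq p\leq\infty$, if it minimises the $\ell^p$ norm of $(\lambda_i)$. We take the following facts from \cite{CTV,CL,HHT,TT}, see also \cite{OV}.

\begin{theorem}\label{known}
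There exist $p$-minimal $k$-partitions. For each of them the functions $\phi_i$ are locally Lipschitz in $\Omega$. If $p=\infty$, all the $\lambda_i$ are equal.
\end{theorem}

Comparison with the torsion function of $\Omega$ gives $\phi_i=O(\dist(\cdot,\partial\Omega)^\alpha)$ for some $\alpha\in(0,1]$ depending only on $\Omega$. This bound and the Lipschitz bound will be used only qualitatively. Removing a polar set from a cell does not affect minimality, so we always choose the representative $D_i=\{\phi_i>0\}$. It contains the original cell as a dense subset. We set
\[
h=(\max_i\lambda_i)^{-1/2}.
\]
Constants $c,C>0$ depend only on $\Omega$, unless stated otherwise, and never on $k$ or $p$. The same applies to the threshold implicit in the words ``for $k$ large''.

\begin{lemma}\label{pareto}
Let $(D_i)$ be $p$-minimal. No $k$-partition $(D_i')$ satisfies $\lambda_1(D_i')\leq\lambda_i$ for all $i$ with at least one strict inequality. Moreover, $\max_i\lambda_i\leq6\min_i\lambda_i$ and $ck^{-1/N}\leq h\leq Ck^{-1/N}$.
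\end{lemma}

\begin{proof}
For $p=\infty$ the first two claims follow from Theorem~\ref{known}. For $p<\infty$ the first is obvious. By the Payne--P\'olya--Weinberger inequality, the second eigenvalue of $D_i$ is at most $(1+4/N)\lambda_i\leq3\lambda_i$. Replacing $D_i$ and $D_j$ by two nodal domains of a second eigenfunction of $D_i$, we find $\lambda_j^p\leq2(3\lambda_i)^p$. The bounds on $h$ follow from the Faber--Krahn inequality and from comparison with $k$ equal cubes.
\end{proof}

From now on $(D_i)$ is $p$-minimal. Except in the statements of Theorems~\ref{shape} and~\ref{equi}, we dilate space by $1/h$ and keep the name $\Omega$. Thus
\[
1/6\leq\lambda_i\leq1,
\]
and Definition~\ref{adm} holds for $r\leq r_0/h$ with the modulus $\omega_h(r)=\omega(hr)$. For fixed $R$, the integral $\int_0^R\omega_h(r)\,dr/r$ tends to $0$ as $k\to\infty$. Constants still refer to the undilated domain.

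\subsection{Stationary families}

A \emph{family} in an open set $G$ is a finite vector $V=(v_i)$ of continuous nonnegative functions in $H^1_{loc}(G)$ such that $v_iv_j=0$ for $i\neq j$ and $-\Delta v_i=\lambda_iv_i$ in $\{v_i>0\}$, with $0<\lambda_i\leq1$. Testing with $(v_i-\eps)_+\psi$ and letting $\eps\to0$ gives Caccioppoli's inequality and
\begin{equation}\label{outer}
\tfrac12\Delta v_i^2=|\nabla v_i|^2-\lambda_iv_i^2\qquad\text{in }G.
\end{equation}
Also, $|V|=\sum_iv_i$ satisfies $-\Delta|V|\leq|V|$. We define $Q_i(v)=\int(|\nabla v|^2-\lambda_iv^2)$ and
\[
T_i(u,v)=(\nabla u\cdot\nabla v-\lambda_iuv)\,\mathrm{Id}-\nabla u\otimes\nabla v-\nabla v\otimes\nabla u .
\]
For $X\in C^1_c(G;\R^N)$ we set
\[
T_i=T_i(v_i,v_i),\qquad T=\sum_iT_i,\qquad \delta_i(X)=\int T_i:DX,\qquad\delta=\sum_i\delta_i .
\]
Thus $\delta_i(X)$ is the first variation of $Q_i$ when $v_i$ is transported by $\mathrm{id}+tX$. The family is \emph{stationary} in $G$ if $\delta(X)=0$ for all such $X$.

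Fix a centre, taken as the origin, with $B_r\Subset G$. Let $\eta=(r^2-|x|^2)_+$, $W=\sum_i\lambda_iv_i^2$, and
\[
H(r)=\int|V|^2\eta,\qquad I(r)=\int(|\nabla V|^2-W)\eta^2,\qquad F=I/H.
\]

\begin{lemma}\label{freq}
For any family, wherever $H>0$ we have $F\geq-r^2$ and
\begin{equation}\label{mono}
\frac{rH'}{H}=N+2+\frac F2,\qquad rF'\geq-2r^2+\frac{\delta(-\eta^2x)}{H}.
\end{equation}
\end{lemma}

\begin{proof}
The lower bound follows from $\int W\eta^2\leq r^2H$. By \eqref{outer}, $I=4\int\eta\,V\cdot(x\cdot\nabla V)$, and scaling gives the identity for $H'$. Next,
\[
rI'=4r^2\int(|\nabla V|^2-W)\eta=4I+4\int(|\nabla V|^2-W)\eta|x|^2 .
\]
Since $D(-\eta^2x)=-\eta^2\mathrm{Id}+4\eta\,x\otimes x$, this becomes
\[
rI'=(N+2)I+8\int\eta|x\cdot\nabla V|^2-2\int W\eta^2+\delta(-\eta^2x).
\]
We conclude by the Cauchy--Schwarz inequality $I^2\leq16H\int\eta|x\cdot\nabla V|^2$.
\end{proof}

\begin{lemma}\label{rigid}
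Let $V$ be stationary in a connected open set $G$.
\begin{enumerate}[\upshape(a)]
\item If $V$ vanishes on a ball, then $V\equiv0$.
\item If $\sum_ic_i\delta_i=0$ in $G$, then the numbers $c_i$ with $v_i\not\equiv0$ are all equal.
\end{enumerate}
\end{lemma}

\begin{proof}
If $H(R)>0$, then by \eqref{mono} $F$ stays bounded above as $r$ decreases from $R$, so $H$ cannot vanish at a positive radius. Hence, if $V$ vanishes near $y$, it vanishes on every ball $B_R(y)\Subset G$, and (a) follows. For (b), discard the null components and let $c_j$ be the smallest coefficient. The family $(\sqrt{c_i-c_j}\,v_i)_i$ is stationary and vanishes on $\{v_j>0\}$, so it is zero.
\end{proof}

We call $X\in C_c^1(\R^N;\R^N)$ \emph{inward} if $\mathrm{id}+tX$ maps $\Omega$ into $\Omega$ for small $t>0$. Fields with compact support in $\Omega$ are inward. So is $\psi(x)(y+b-x)$, where $y,r,b$ are as in Definition~\ref{adm} and $\psi\geq0$ is a $C^1$ function vanishing outside $B_r(y)$.

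\begin{lemma}\label{weights}
There are $a_i>0$ such that the family $U=(u_i)=(a_i\phi_i)$ in $\R^N$ satisfies $\delta(X)\geq0$ for every inward $X$. In particular, $U$ is stationary in $\Omega$, and $\bigcup_iD_i$ is dense in $\Omega$.
\end{lemma}

\begin{proof}
Consider the convex cone in $\R^k$ generated by the vectors $(\delta_i(X))_i$, computed for the family $(\phi_i)$, with $X$ inward. It contains no vector with all entries negative. Otherwise, composing the corresponding diffeomorphisms would lower all the eigenvalues. By separation there are $a_i\geq0$, not all zero, with the required inequality. Lemma~\ref{rigid}(a) shows that $U$ vanishes on no ball in $\Omega$, which gives the remaining claims.
\end{proof}

In what follows $T_i$, $T$ and $\delta_i$ refer to $U$, and
\[
m(E)=\int_E|U|^2,\qquad w(y)=m(B_1(y)),\qquad\sigma=|\nabla U|^2+|U|^2 .
\]

\section{Local estimates under a doubling assumption}\label{local}

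Let $M(z,r)=\sup_{B_r(z)}|U|$.

\begin{lemma}\label{small}
Let $R\geq4$ and $K\geq1$, and let $k$ be large, depending also on $R$ and $K$. Suppose that $z\in\overline\Omega$ and $m(B_{2R}(z))\leq Km(B_{R/2}(z))$. Then, with $C$ and $\gamma$ depending also on $R$ and $K$,
\begin{align}
m(B_{2r}(z))&\leq Cm(B_r(z)) &&\text{for }0<r\leq R/4,\notag\\
M(z,s)&\leq C(s/r)^\gamma M(z,r)&&\text{for }0<r\leq s\leq R/2.\label{growth}
\end{align}
If $U(z)=0$, then also
\begin{equation}\label{decay}
M(z,r)\leq C(r/s)^{\alpha/2}M(z,s)\qquad\text{for }0<r\leq s\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=0$. The field $\eta^2(b-x)$ is inward, hence
\[
-\delta(-\eta^2x)\leq\delta(\eta^2b)\leq12r^2\omega_h(r)\int(|\nabla U|^2+W)\eta\leq3\omega_h(r)(rI'+8r^2H).
\]
We have $rI'/H=rF'+F(N+2+F/2)$, so \eqref{mono} yields
\begin{equation}\label{almost}
rF'\geq-Cr^2-C\omega_h(r)(1+F^2).
\end{equation}
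The hypothesis and Caccioppoli's inequality bound $F(R)$. Since $F\geq-R^2$ and $\int_0^R\omega_h\,dr/r$ is as small as we wish, a continuity argument gives $|F|\leq C$ on $(0,R]$. Put $\tilde H=r^{-N-2}H$. Then $r\tilde H'/\tilde H=F/2$, and, as $|U|$ is a subsolution,
\[
cM(0,r/2)^2\leq\tilde H(r)\leq CM(0,r)^2 .
\]
The first two inequalities follow.

If $U(0)=0$, then $\tilde H(r)=O(r^{2\alpha})$, so $\limsup_{r\to0}F\geq4\alpha$. By \eqref{almost}, $F\geq2\alpha$ on an interval $(0,c]$. There $\tilde H(r)/r^\alpha$ is nondecreasing, which proves \eqref{decay}.
\end{proof}

We now fix three radii. By (L1), there is $R_1\geq2$ such that, for $k$ large and $\dist(y,\Omega)\leq1$, the set $\Omega\cap B_{R_1-1}(y)$ contains a ball with first eigenvalue less than $1/6$. If this ball met at most one cell, it could replace a cell, against Lemma~\ref{pareto}. Therefore
\begin{equation}\label{two}
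\text{at least two cells meet }B_{R_1-1}(y).
\end{equation}
We put $R_2=(2A+2)(R_1+1)$ and $R_3=30R_2$.

\begin{definition}
A point $y\in\R^N$ is \emph{$K$-tame} if $0<m(B_{R_3}(y))\leq Kw(y)$.
\end{definition}

In the next two lemmas $k$ is large and all constants may depend on $K$. For $x\in D_i$ we write $d(x)=\min\{1,\dist(x,\partial D_i)\}$.

\begin{lemma}\label{escape}
There is $d_*>0$ with the following property. Let $y$ be $K$-tame, let $U$ be normalised so that $w(y)=1$, and let $x\in D_i\cap B_{R_2+1}(y)$.
\begin{enumerate}[\upshape(a)]
\item We have $c\,d(x)^\gamma\leq u_i(x)\leq Cd(x)^{\alpha/2}$.
\item A curve $\Gamma$ in $D_i$, parametrised by arc length and of length at most $1/2$, joins $x$ to a point where $d\geq d_*$ and satisfies $d(\Gamma(t))\geq ct$.
\item We have $\int_{B_1(x)}u_i^2\geq c$. Hence at most $C$ cells meet $B_{R_2+1}(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
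Lemma~\ref{small} applies with $R=2(R_2+5)$ at every $z\in\overline\Omega\cap B_{R_2+4}(y)$, and $c\leq M(z,1)\leq C$ at these points. Harnack's inequality gives
\begin{equation}\label{harnack}
M(x,d(x)/2)\leq Cu_i(x).
\end{equation}
So (a) holds, even on $B_{R_2+3}(y)$, by \eqref{growth} at $x$ and \eqref{decay} at a nearest point of $\partial D_i$.

We claim that there are $d_0,c_1>0$ such that, if $x\in D_i\cap B_{R_2+3}(y)$ and $d(x)\leq d_0$, some point $x'$ satisfies
\[
|x'-x|\leq d(x)/2,\qquad u_i(x')\geq(1+c_1)u_i(x).
\]
Consider $v(\xi)=u_i(x+d(x)\xi)/u_i(x)$ on $B_1$. By \eqref{growth}, \eqref{decay} and \eqref{harnack}, we have $v(\xi)\leq C|\xi-\xi_0|^{\alpha/2}$ for some $\xi_0\in\partial B_1$. If the claim failed, a sequence of such functions would converge to a harmonic function with the same bound and with a local maximum, equal to $1$, at the origin. This is impossible.

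Choose an integer $J$ with $(1+c_1)^J>C(J+1)^\gamma$, where $C$ is the constant in the next display. Let $d_*=\min\{d_0/2,1/(4J+4)\}$. If $d(x)<d_*$, set $x_0=x$ and $x_{j+1}=x_j'$ as long as $d(x_j)<2d(x)$. Then $|x_j-x|\leq jd(x)$, so for $j\leq J$
\[
(1+c_1)^ju_i(x)\leq M(x,(j+1)d(x))\leq C(j+1)^\gamma u_i(x).
\]
The process thus stops in fewer than $J$ steps. It yields a polygonal line of length at most $Jd(x)$, on which $d\geq2^{-J}d(x)$, and at whose end $d$ has at least doubled. We repeat this until $d\geq d_*$. Summing a geometric series proves (b). Finally, (c) follows from (a) near the endpoint of $\Gamma$.
\end{proof}

The next result is a quantitative form of Lemma~\ref{rigid}(b).

\begin{lemma}\label{link}
Let $y$ be $K$-tame and let $D_i$ and $D_j$ meet $B_{R_1}(y)$. For all numbers $c_1,\ldots,c_k$,
\[
|c_i-c_j|\,w(y)\leq C\sup\Big\{\Big|\sum_lc_l\delta_l(X)\Big| : X\in C_c^\infty(\Omega\cap B_{R_2}(y)),\ |DX|\leq1\Big\}.
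\]
\end{lemma}

\begin{proof}
Take a sequence of counterexamples $U^n$, $\Omega_n$, $(c^n_l)$ with real coefficients, $y=0$ and $w(0)=1$. Boundedly many cells meet $B_{R_2}$, and we relabel them. Their eigenfunctions are equicontinuous on $B_{R_2}$, by Lemma~\ref{escape}(a) and interior gradient estimates. Along a subsequence they converge uniformly, and weakly in $H^1$, to a family $V$. Both $U^n$ and $V$ satisfy \eqref{outer}, so the convergence is strong in $H^1_{loc}(B_{R_2})$.

We may assume that $\min\{1,\dist(\cdot,\R^N\setminus\Omega_n)\}$ converges locally uniformly. Let $\Omega_\infty$ be the set where the limit is positive. Then $V=0$ outside $\Omega_\infty$. By (L2), $\Omega_\infty\cap B_{R_1+1}$ lies in one component $G$ of $\Omega_\infty\cap B_{R_2}$, and $V$ is stationary in $G$.

Let $\mathcal I$ be the set of indices $l$ with $v_l\not\equiv0$ in $G$. By Lemma~\ref{escape}, $\sup_{B_t(x)}u^n_l\geq ct^\gamma$ whenever $x\in D^n_l\cap B_{R_2}$ and $t\leq d_*$. Hence $i,j\in\mathcal I$, and a fixed compact subset of $G$ meets, for large $n$, only cells with index in $\mathcal I$. Adding a constant to the $c_l^n$ changes nothing, because $U^n$ is stationary. So we may normalise $\min_{\mathcal I}c_l^n=0$ and $\max_{\mathcal I}c_l^n=1$. The suprema in the statement then tend to zero. In the limit $\sum_{\mathcal I}c_l\delta_l=0$ in $G$ with nonconstant coefficients, contrary to Lemma~\ref{rigid}(b).
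\end{proof}

\section{The second variation and a uniform doubling inequality}\label{second}

We start from the second order condition for minimality.

\begin{proposition}\label{secvar}
Let $v_i\in H^1_0(D_i)$ and $\mathcal E=\sum_iQ_i(v_i)$. There are numbers $g_i$ and a matrix field $S$ such that $\int|S|^2\sigma\leq C\mathcal E$ and
\[
\sum_i\int\big(T_i(u_i,v_i)-g_iT_i\big):DX=\int\sigma S:DX\qquad\text{for all }X\in C_c^\infty(\Omega;\R^N).
\]
\end{proposition}

\begin{proof}
Put $b_i(X)=\int T_i(u_i,v_i):DX$ and $\|X\|^2=\int|DX|^2\sigma$. Suppose that $\delta_i(X)=0$ for all $i$. For $Y\in C_c^\infty(\Omega;\R^N)$ let $\Phi_t=\mathrm{id}+tX+t^2Y$. Since $Q_i(u_i+tv_i)=t^2Q_i(v_i)$, a change of variables gives
\[
Q_i\big((u_i+tv_i)\circ\Phi_t^{-1}\big)=t^2\big[Q_i(v_i)+2b_i(X)+r_i(X)+\delta_i(Y)\big]+O(t^3),
\]
where $r_i(X)$ does not depend on $Y$ and $\sum_i|r_i(X)|\leq C\|X\|^2$. By Lemma~\ref{rigid}(b), the range of $Y\mapsto(\delta_i(Y))_i$ is the whole hyperplane of vectors with zero sum. So we can choose $Y$ making all the brackets equal. They cannot be negative, or else the partition $(\Phi_t(D_i))$ would have strictly smaller eigenvalues. Summing over $i$,
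\[
\mathcal E+2\sum_ib_i(X)+C\|X\|^2\geq0 .
\]
Replacing $X$ by its multiples, we get $|\sum_ib_i(X)|\leq C\mathcal E^{1/2}\|X\|$ on the common kernel of the $\delta_i$. By the Hahn--Banach and Riesz theorems, $\sum_ib_i(X)=\int\sigma S:DX$ on this kernel, with $S$ as required. The difference of the two sides, for general $X$, is then a linear combination of the $\delta_i$.
\end{proof}

\begin{corollary}\label{coarse}
Let $\zeta_i:\R^N\to\mathbb C$ be $\ell$-Lipschitz and let $Z_i=\supp\nabla\zeta_i$. There are numbers $g_i$ and a measure $\mu$ with
\[
\mu(\R^N)\leq C\ell^2\sum_i\int_{B_{R_3}(Z_i)}u_i^2
\]
such that the functions $f_i=\zeta_i-g_i$ have the following properties.
\begin{enumerate}[\upshape(a)]
\item In $\Omega$, $\dv(\sum_if_iT_i)=\dv(\sigma S)$ for some $S$ with $|S|^2\sigma\,dx\leq\mu$.
\item Let $y$ be $K$-tame and $k$ large. If $D_i$ and $D_j$ meet $B_{R_1}(y)$, then
\[
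|f_i(x)-f_j(x')|^2\,w(y)\leq C_K\,\mu(B_{R_3}(y))\qquad\text{for all }x,x'\in B_{R_1}(y).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
We may treat real and imaginary parts separately. For $v_i=\zeta_iu_i$ we have
\[
Q_i(v_i)=\int|\nabla\zeta_i|^2u_i^2,\qquad |T_i(u_i,v_i)-\zeta_iT_i|\leq C|\nabla\zeta_i|\,u_i\,\sigma^{1/2}.
\]
We apply Proposition~\ref{secvar} and absorb the last difference in $\sigma S$. This gives (a), with
\[
\mu=\Big(|S|^2\sigma+\ell^2\sum_iu_i^2\mathbf 1_{B_{R_3}(Z_i)}\Big)dx .
\]
For (b), use Lemma~\ref{link} with $c_l=f_l(y)$. As $\int_{B_{R_2}(y)}\sigma\leq C_Kw(y)$, part (a) bounds the left-hand side by $C_K(\mu(B_{R_2}(y))+\ell^2w(y))$. The second term is needed only if both $D_l$ and $Z_l$ meet $B_{R_2}(y)$ for some $l$. In that case $\ell^2w(y)\leq C_K\mu(B_{R_3}(y))$ by Lemma~\ref{escape}(c).
\end{proof}

We do not yet know that all points are tame. However, tame points always carry most of the mass, and this is enough to show that $U$ varies in every direction.

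\begin{proposition}\label{elliptic}
There is $C_0$ such that, for $k$ large, every unit vector $e$ and every Lipschitz function $\psi\geq0$ with compact support satisfy
\[
\int\psi\,dm\leq C_0\int\psi|\partial_eU|^2+C_0\Lip(\psi)\,m(B_{C_0}(\supp\psi)).
\]
\end{proposition}

\begin{proof}
We find $L\geq R_3$ such that, for every bounded open set $E$,
\begin{equation}\label{sets}
m(E)\leq C\int_{E^*}|\partial_eU|^2+\tfrac12m(E^*),\qquad E^*=B_{5L}(E).
\end{equation}
This suffices. Indeed, take $E=\{\psi>t\}$ and integrate in $t$. On the right-hand side there appears the weight $\sup_{B_{5L}(x)}\psi$, which is at most $\psi(x)+5L\Lip(\psi)$. We absorb $\frac12\int\psi\,dm$ and use Caccioppoli's inequality for the remainder.

We have $|B_1|m(E)\leq\int_{B_1(E)}w$. We split $B_1(E)$ into three parts, choosing constants $K$, $\tau$ and $L$ in this order.

The points that are not $K$-tame contribute at most $K^{-1}|B_{R_3}|m(E^*)$. We fix $K$ so that this equals $\frac14|B_1|m(E^*)$.

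The $K$-tame points $y$ for which
\[
\int_{B_{R_3}(y)}|U(x+Le)-U(x)|^2dx>\tau w(y)
\]
contribute at most $\tau^{-1}|B_{R_3}|L^2\int_{E^*}|\partial_eU|^2$.

Let $E'$ be the set of the remaining points. For $y\in E'$ put $y'=y+Le$. If $\tau\leq1/4$, then $w(y')\geq w(y)/4$ and $y'$ is $16K$-tame. By \eqref{two} and Lemma~\ref{escape}(c), there are two indices $i(y)\neq j(y)$ such that $u_i^2$ and $u_j^2$ have integral at least $cw(y)$ over $B_{R_1}(y)$. We fix $\tau<c$, so that both cells also meet $B_{R_1}(y')$.

By averaging over all choices of signs $s_l=\pm1$, we find one for which the set $E''=\{y\in E': s_{i(y)}\neq s_{j(y)}\}$ carries at least half of $\int_{E'}w$. Let $\chi$ take values in $[0,1]$, be $1/L$-Lipschitz, equal $1$ on $B_{2L}(E)$ and vanish outside $B_{3L}(E)$. We apply Corollary~\ref{coarse} to
\[
\zeta_l(x)=s_l\,\chi(x)\exp(\mathrm i\pi x\cdot e/L),
\]
obtaining $\mu(\R^N)\leq CL^{-2}m(E^*)$. For $y\in E''$, whatever the constants $g_l$,
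\[
|(f_i-f_j)(y)-(f_i-f_j)(y')|=4 .
\]
Hence $w(y)\leq C\mu(B_{R_3}(y))+C\mu(B_{R_3}(y'))$. Integrating over $E''$ gives $\int_{E'}w\leq CL^{-2}m(E^*)$, with $C$ independent of $L$. For $L$ large, \eqref{sets} follows.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}[Doubling]\label{doubling}
For $k$ large and every $p$-minimal $k$-partition of an admissible domain,
\[
\int_{B_{2r}(y)}|U|^2\leq C\int_{B_r(y)}|U|^2\qquad\text{for all }y\in\overline\Omega,\ r>0 .
\]
\end{theorem}

\begin{proof}
Let $c_0=1/(4C_0)$. Fix $r_1\leq r_0/3$ with $12\omega(3r_1)\leq c_0$, and put $s_1=r_1/h$. We claim that
\begin{equation}\label{threeballs}
m(B_{2s}(y))\leq C_1m(B_s(y))+C_1s^{-1}m(B_{4s}(y))\qquad\text{for }C_0\leq s\leq s_1 .
\end{equation}
Let $y=0$. We denote by $\mathcal R$ any quantity bounded by $Cs^{-1}m(B_{4s})$. Fix a smooth nonincreasing function $\varphi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[3,\infty)$, such that $\varphi(2)>0$ and
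\[
-t\varphi'(t)\geq(4/c_0)\varphi(t)\qquad\text{for }t\geq1 .
\]
With $t=|x|/s$ and $\hat x=x/|x|$, set $\Phi(x)=\varphi(t)$ and $\Psi(x)=-t\varphi'(t)$. By \eqref{outer},
\begin{equation}\label{gradmass}
\int\Phi|\nabla U|^2\leq\int\Phi\,dm+\mathcal R,\qquad\int\Psi|\nabla U|^2\leq\int\Psi\,dm+\mathcal R .
\end{equation}
Using a partition of unity on the sphere, split $\Psi$ into boundedly many pieces, on each of which $|\hat x-e|^2\leq c_0$ for a fixed unit vector $e$. On such a piece $|\partial_eU|^2\leq2|\partial_rU|^2+2c_0|\nabla U|^2$. Proposition~\ref{elliptic} and \eqref{gradmass} then give
\begin{equation}\label{radial}
c_0\int\Psi\,dm\leq\int\Psi|\partial_rU|^2+\mathcal R .
\end{equation}

Let $b$ be the vector of Definition~\ref{adm} for the radius $3s$. The field $X=\Phi(b-x)$ is inward, and
\[
DX=-\Phi\,\mathrm{Id}+\Psi(\hat x-b/|x|)\otimes\hat x,
\]
with $|b|/|x|\leq c_0/2$ on $\supp\Psi$. By \eqref{outer}, $\int(|\nabla U|^2-W)\dv X=\frac12\int\Delta(\dv X)\,dm$ is of type $\mathcal R$. So $\delta(X)\geq0$ implies
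\[
\int\Psi|\partial_rU|^2\leq\int\Phi|\nabla U|^2+\frac{c_0}2\int\Psi|\nabla U|^2+\mathcal R .
\]
Combining this with \eqref{gradmass} and \eqref{radial}, we obtain
\[
2\int_{\{|x|\geq s\}}\Phi\,dm\leq\frac{c_0}2\int\Psi\,dm\leq\int\Phi\,dm+\mathcal R,
\]
which proves \eqref{threeballs}.

The radius $s_1$ is a fixed fraction of $\diam\Omega$. Hence some ball of radius $s_1$ centred in $\overline\Omega$ has mass at least $c\,m(\Omega)$, and its centre is joined to any point of $\overline\Omega$ by a chain in $\overline\Omega$ of boundedly many steps of length at most $s_1$. For consecutive points $y',y$ of the chain, \eqref{threeballs} gives
\[
m(B_{s_1}(y))\geq C_1^{-1}m(B_{s_1}(y'))-s_1^{-1}m(\Omega).
\]
As $s_1\to\infty$ with $k$, there is $K_1\geq2C_1$ such that $m(\Omega)\leq K_1m(B_{s_1}(y))$ for all $y\in\overline\Omega$. This proves the theorem for $r\geq s_1$.

Let $s_0=\max\{C_0,2C_1K_1\}$ and $s_0\leq s\leq s_1$. If $m(B_{4s}(y))\leq K_1m(B_{2s}(y))$, then the last term in \eqref{threeballs} can be absorbed, and $m(B_{2s}(y))\leq K_1m(B_s(y))$. By downward induction the theorem holds for $r\geq s_0$. Lemma~\ref{small}, with $R=4s_0$, covers the smaller radii.
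\end{proof}

In particular, all points of $\overline\Omega$ are $K$-tame for a fixed $K$, and the results of Section~\ref{local} apply everywhere.

\section{The shape of the cells}\label{shapesec}

We state the main theorem in the original scale. Recall that $h$ is comparable to $k^{-1/N}$.

\begin{theorem}[Uniform geometry]\label{shape}
Let $\Omega\subset\R^N$ be admissible. There are $k_0$ and $C$, depending only on $\Omega$, such that the following holds for all $p\in[1,\infty]$ and $k\geq k_0$. Every cell $D_i$ of every $p$-minimal $k$-partition contains a point $x_i$ with these properties.
\begin{enumerate}[\upshape(i)]
\item $B_{h/C}(x_i)\subset D_i\subset B_{Ch}(x_i)$.
\item Every $x\in D_i$ is joined to $x_i$ by a curve $\Gamma$ in $D_i$, parametrised by arc length from $x$, with $\dist(\Gamma(t),\partial D_i)\geq t/C$.
\item The closure of $D_i$ meets the closures of at most $C$ cells.
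\end{enumerate}
\end{theorem}

\begin{remark}
Property (ii) is the John condition. By Bojarski's theorem \cite{Boj}, it implies that, for $1\leq q<N$ and $v\in W^{1,q}(D_i)$,
\[
\inf_{c\in\R}\|v-c\|_{L^{Nq/(N-q)}(D_i)}\leq C(\Omega,q)\|\nabla v\|_{L^q(D_i)} .
\]
\end{remark}

The proof rests on the following estimate. A Poincar\'e inequality would give a factor $Cr^2$ in it. The point is to gain over this factor.

\begin{proposition}\label{variance}
In the setting of Corollary~\ref{coarse}, with real $\zeta_i$ and $k$ large, let $f=f_i$ on $D_i$. For every $\eps>0$ there is $r_\eps$, depending only on $\eps$ and the undilated domain, such that
\[
\Var_m(f;B_r(y))\leq\eps r^2\mu(\R^N)
\]
whenever $y\in\overline\Omega$ and $r$ is a power of $2$ with $r_\eps\leq r\leq\diam\Omega$.
\end{proposition}

\begin{proof}
Oscillations of $f$ are taken over $\bigcup_iD_i$. By Corollary~\ref{coarse}(b), (L2) and Theorem~\ref{doubling}, for each fixed $R$ and all $y\in\overline\Omega$,
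\begin{equation}\label{osc}
\big(\osc_{B_R(y)}f\big)^2w(y)\leq C_R\,\mu(B_{C_R}(y)).
\end{equation}

We first average the stress tensor. Let $\chi\geq0$ be smooth, radial, supported in $B_1$ and equal to $1$ on $B_{1/2}$. Put $\chi_\rho=\chi(\cdot/\rho)$ and
\[
\mathsf T=-\tfrac12T*\chi_\rho=\sum_i(\nabla u_i\otimes\nabla u_i)*\chi_\rho-\tfrac14(|U|^2*\Delta\chi_\rho)\,\mathrm{Id}.
\]
This tensor is smooth, symmetric, and divergence free in $\Omega_\rho=\{y\in\Omega:\dist(y,\partial\Omega)>\rho\}$. By Proposition~\ref{elliptic}, for $|e|=1$,
\[
\mathsf T(y)e\cdot e\geq c\,m(B_{\rho/2}(y))-C\rho^{-1}m(B_{2\rho}(y)).
\]
By Theorem~\ref{doubling} we can fix $\rho$ so large that $cw\,\mathrm{Id}\leq\mathsf T\leq Cw\,\mathrm{Id}$ in $\Omega_\rho$. The measure $\nu=(\tr\mathsf T)\,dx$ is then doubling there.

Let $\bar f=((f|U|^2)*\chi_\rho)/(|U|^2*\chi_\rho)$. At $y\in\Omega_\rho$,
\[
|\nabla\bar f|+w^{-1}\big|\bar f\,\mathsf T+\tfrac12(fT)*\chi_\rho\big|\leq C\osc_{B_\rho(y)}f,\qquad
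|(\sigma S)*\chi_\rho|^2\leq Cw\,\mu(B_\rho(y)).
\]
By Corollary~\ref{coarse}(a) and \eqref{osc}, we have $\dv(\bar f\,\mathsf T)=\dv(Z\nu)$ in $\Omega_\rho$ for a matrix field $Z$ such that
\[
(|\nabla\bar f|^2+|Z|^2)(y)\,w(y)\leq C\mu(B_C(y)).
\]
We apply Proposition~\ref{necas}, rescaled, to estimate $\Var_\nu(\bar f;B_{2r}(y))$. For $r\geq1$ and any constant $c$,
\[
\int_{B_r(y)}|f-c|^2dm\leq C\int_{B_{2r}(y)}\big(|\bar f(z)-c|^2+(\osc_{B_\rho(z)}f)^2\big)w(z)\,dz .
\]
Consequently, for every $\eps>0$,
\begin{equation}\label{interior}
\Var_m(f;B_r(y))\leq(\eps r+C_\eps)^2\mu(B_{Cr}(y))\qquad\text{if }B_{40r}(y)\subset\Omega
\end{equation}
and $r\geq\rho$. Thanks to \eqref{osc}, this extends to all $r\geq\kappa:=1/(80A^2)$.

It remains to reach the boundary. For $x\in\overline\Omega$ and $1\leq r\leq\diam\Omega$, choose measurably, by (L1), a ball $B_{r/A}(x_r)\subset\Omega\cap B_r(x)$. Let $f^r(x)$ be the $m$-average of $f$ on $B_{\kappa r}(x_r)$. Suppose that $|x-x'|\leq r$ and $r'\in\{r,2r\}$. By (L2), $x_r$ and $x'_{r'}$ are linked by a chain of boundedly many balls of radius $2\kappa r$, with consecutive centres at distance at most $\kappa r$, to which \eqref{interior} applies. By doubling,
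\begin{equation}\label{chain}
|f^r(x)-f^{r'}(x')|^2\leq C(\eps r+C_\eps)^2\frac{\mu(B_{Cr}(x))}{m(B_r(x))}.
\end{equation}
By \eqref{osc}, the same bound with $r=1$ holds for $|f(x)-f^1(x)|^2$. By Fubini's theorem and doubling, the last fraction has $m$-integral at most $C\mu(\R^N)$. Summing over dyadic scales, we get
\[
\|f-f^r\|_{L^2(m)}\leq C\big(\eps r+C_\eps\log(2r)\big)\mu(\R^N)^{1/2}.
\]
By \eqref{chain}, the norm of $f^r-f^r(y)$ in $L^2(B_r(y),m)$ obeys the same bound. As $\eps$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shape}]
We work in the dilated domain and consider the cell $D_1$.

We begin with the diameter. Fix $y\in D_1$ and a large integer $J$, and suppose that $D_1\not\subset B_{2^{3J+2}}(y)$. Put
\[
A_j=\{2^j\leq|x-y|<2^{j+1}\},\qquad\beta_j=\int_{A_j}u_1^2 .
\]
The connected set $D_1$ crosses $A_j$ for $j\leq3J+1$. By Lemma~\ref{escape}(c) and Theorem~\ref{doubling}, there is $C_2$ independent of $J$ such that
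\begin{equation}\label{poly}
C_2^{-J}w(y)\leq\beta_j\leq C_2^Jw(y)\qquad\text{for }J\leq j\leq3J .
\end{equation}
For such $j$, let $\zeta_1$ be radial, pass linearly from $0$ to $1$ across the middle third of $A_j$, and be constant on either side. Let $\zeta_i=0$ for $i\neq1$. Corollary~\ref{coarse} gives $\mu(\R^N)\leq C4^{-j}\beta_j$. On $D_1\cap A_{j-1}$ and $D_1\cap A_{j+1}$ the function $f$ takes two constant values differing by $1$. Proposition~\ref{variance} with $r=2^{j+2}$ therefore yields
\[
\min\{\beta_{j-1},\beta_{j+1}\}\leq\eps_J\beta_j\qquad\text{for }J\leq j\leq3J,
\]
where $\eps_J\to0$ as $J\to\infty$, uniformly over all minimal partitions. Start from $j=2J$ and move to the neighbour with the smaller value. At each later step the minimum cannot be attained at the index we came from. Thus $\min\{\beta_J,\beta_{3J}\}\leq\eps_J^J\beta_{2J}$. This contradicts \eqref{poly} once $\eps_J<C_2^{-2}$. Hence $\diam D_1\leq C$.

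By Lemma~\ref{escape}(b) there is $x_1\in D_1$ with $d(x_1)\geq d_*$. This proves (i), and (iii) follows by comparing volumes.

We turn to (ii) and normalise $w(x_1)=1$. We claim that, for a uniform $\eps>0$, the set $\{x\in D_1:d(x)\geq d_*\}$ lies in one component of $\{u_1>\eps\}$. Suppose instead that, along a sequence of minimal partitions and numbers $\eps_n\to0$, the point $x_1=0$ and another point of this set lie in different components. Let $O_n$ be the component of $0$ and put $v_n=(u_1-\eps_n)\mathbf 1_{O_n}\in H^1_0(D_1)$. Then
\[
Q_1(v_n)=\lambda_1\eps_n\int v_n\to0 .
\]
Proposition~\ref{secvar} gives numbers $g_i^n$, normalised by $g_1^n=0$, such that
\begin{equation}\label{neck}
\Big|\int T_1(u_1,v_n):DX-\sum_ig_i^n\delta_i(X)\Big|\leq o(1)\|DX\|_\infty
\end{equation}
for $X$ supported in $\Omega_n\cap B_R$, with $R$ fixed. By Lemma~\ref{link} and (L2), the $g_i^n$ corresponding to cells meeting $B_R$ are bounded.

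The compactness argument of Lemma~\ref{link} now applies on every fixed ball. We obtain a limit family which is stationary in a connected open set $G\Subset\Omega_\infty$ containing the limits of the two points. The functions $v_n$ and $(u_1-\eps_n)_+-v_n$ are equicontinuous and bounded in $H^1$. Their limits $v$ and $v'$ satisfy $vv'=0$, add up to the limit of $u_1$, and are both nonzero in $G$ by Lemma~\ref{escape}(a). So we may count them as two separate members of the limit family. Passing to the limit in \eqref{neck} gives a vanishing combination of first variations, with coefficient $1$ for $v$ and $0$ for $v'$. This contradicts Lemma~\ref{rigid}(b), and the claim is proved.

By Lemma~\ref{escape}(a), $d\geq c$ on $\{u_1>\eps\}$. Cover the component in the claim by boundedly many balls of radius $c/4$ centred on it. It follows that each point of $D_1$ with $d\geq d_*$ is joined to $x_1$ by a polygonal line of bounded length on which $d\geq c/2$. Appending this line to the curve of Lemma~\ref{escape}(b) proves (ii).
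\end{proof}

\section{Equidistribution for the min-max problem}\label{equisec}

In this section $p=\infty$. We write $\mathfrak L_k(\Omega)=h^{-2}$ for the minimal energy. For a bounded open set $E$, let $P(E)$ be the largest number of disjoint open subsets of $E$ with first eigenvalue at most $1$. Define
\[
\varrho_N=\sup\{P(Q)/|Q| : Q\text{ an open cube}\}.
\]
This number is positive, and it is finite by the Faber--Krahn inequality. Let $E_{-t}=\{x:\dist(x,\R^N\setminus E)>t\}$.

\begin{theorem}[Equidistribution]\label{equi}
Let $\Omega$ be admissible. There are $k_0$ and $C$, depending only on $\Omega$, such that for every $\infty$-minimal $k$-partition with $k\geq k_0$ and every open set $E\subset\Omega$,
\[
\varrho_N|E_{-Ch}|\leq h^N\,\#\{i:D_i\cap E\neq\emptyset\}\leq\varrho_N|B_{Ch}(E)| .
\]
In particular, a cube in $\Omega$ of side $Rh$, $R\geq1$, meets $\varrho_NR^N+O(R^{N-1})$ cells, and
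\[
\mathfrak L_k(\Omega)=\Big(\frac{k}{\varrho_N|\Omega|}\Big)^{2/N}\big(1+O(k^{-1/N})\big).
\]
\end{theorem}

\begin{proof}
We first show that, for some $t$ depending only on $N$ and all bounded open $E$,
\begin{equation}\label{packing}
\varrho_N|E_{-t}|\leq P(E)\leq\varrho_N|B_{2t}(E)| .
\end{equation}
Take a cube $Q$ with $P(Q)/|Q|$ close to $\varrho_N$. Replacing $Q$ by an integer multiple does not lower this ratio, so $P(Q)$ may be assumed large. An $\infty$-minimal $P(Q)$-partition of $Q$ has eigenvalues at most $1$. By Theorem~\ref{shape} for the cube, its cells have diameter at most a dimensional constant $t$. Mark a point in each cell and repeat the partition periodically. On average over translations, $E_{-t}$ contains $|E_{-t}|P(Q)/|Q|$ marked points, and their cells lie in $E$. This proves the lower bound.

For the upper bound, place $n\geq c_E|Q|$ disjoint translates of $\overline E$ in a large cube $Q$, and apply the lower bound to their complement in $Q$. We get
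\[
nP(E)+\varrho_N\big(|Q_{-t}|-n|B_{2t}(E)|\big)\leq P(Q)\leq\varrho_N|Q| .
\]
Dividing by $n$ and letting $Q$ grow completes the proof of \eqref{packing}.

Now dilate so that $h=1$. Then $P(\Omega)=k$. Otherwise, by discarding sets, we would obtain a minimal $k$-partition whose cells are not dense, against Lemma~\ref{weights}. It follows that at least $P(E)$ cells meet $E$, since these cells could be replaced by $P(E)$ subsets of $E$. On the other hand, by Theorem~\ref{shape} they all lie in $B_C(E)$, so there are at most $P(B_C(E))$ of them. The first assertion now follows from \eqref{packing}. The other two are the cases where $E$ is a cube or $E=\Omega$.
\end{proof}

\begin{remark}
For $p=\infty$, the honeycomb conjecture is the statement that $1/\varrho_2$ is the first eigenvalue of the regular hexagon of unit area.
\end{remark}

\appendix

\section{An inequality for divergence free elliptic tensors}

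Let $0<\theta<1$. In this appendix $\mathsf T$ is a smooth symmetric positive definite matrix field on $\overline{B_{16}}$, and $\nu=(\tr\mathsf T)\,dx$. We assume that
\[
\dv\mathsf T=0,\qquad\mathsf T\geq\theta(\tr\mathsf T)\,\mathrm{Id},
\]
and that $\theta\nu(B_{2r}(x))\leq\nu(B_r(x))$ whenever $B_{2r}(x)\subset B_{16}$. Constants depend on $N$ and $\theta$.

The operator $\mathcal L=(\tr\mathsf T)^{-1}\dv(\mathsf T\nabla\,\cdot\,)$ is symmetric with respect to $\nu$. It also equals $(\tr\mathsf T)^{-1}\mathsf T:D^2$, which is uniformly elliptic in nondivergence form. By the theorem of Krylov and Safonov \cite{KS}, nonnegative solutions of $\partial_tu=\mathcal Lu$ satisfy the scale invariant interior parabolic Harnack inequality, with constants depending only on $N$ and $\theta$.

\begin{lemma}\label{poincare}
If $B_{3r}(x_0)\subset B_{16}$ and $f$ is smooth, then
\[
\Var_\nu(f;B_r(x_0))\leq Cr^2\int_{B_{3r}(x_0)}|\nabla f|^2d\nu .
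\]
\end{lemma}

\begin{proof}
Let $x_0=0$. Let $q_t(x,y)$ be the symmetric heat kernel of $\mathcal L$ on $B_{3r}$, relative to $\nu$, with conormal boundary condition. The function $\int_{B_{2r}}q_t(x,y)\,d\nu(y)$, extended by $1$ for $t\leq0$, solves the heat equation in $B_{2r}\times\R$. By Harnack's inequality its value at $x=0$, $t=r^2$ is at least $c$. So $q_{r^2}(0,y_0)\geq c/\nu(B_{2r})$ for some $y_0\in B_{2r}$. Applying Harnack's inequality once in each variable, and doubling, we get $q_{3r^2}\geq c/\nu(B_r)$ on $B_r\times B_r$. It remains to use the following consequence of the spectral theorem:
\[
\iint q_t(x,y)|f(x)-f(y)|^2d\nu(x)\,d\nu(y)\leq2t\int_{B_{3r}}\mathsf T\nabla f\cdot\nabla f .\qedhere
\]
\end{proof}

\begin{proposition}\label{necas}
For every $\eps>0$ there is $C_\eps$ such that, if $f$ is smooth and $\dv(f\mathsf T)=\dv(Z\nu)$ in $B_{16}$ for a matrix field $Z$, then
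\[
\Var_\nu(f;B_1)\leq\eps\int_{B_{16}}|\nabla f|^2d\nu+C_\eps\int_{B_{16}}|Z|^2d\nu .
\]
\end{proposition}

\begin{proof}
If not, there are $\mathsf T_n$, $f_n$ and $Z_n$ with $\nu_n(B_{16})=1$ and
\[
\Var_{\nu_n}(f_n;B_1)=1,\qquad\int|\nabla f_n|^2d\nu_n\leq1/\eps,\qquad\int|Z_n|^2d\nu_n\to0 .
\]
Below, $C$ may depend on $\eps$. By Lemma~\ref{poincare}, after subtracting constants, $f_n$ is bounded in $L^2(B_5,\nu_n)$. Along a subsequence, $\nu_n\rightharpoonup\nu$ and $\mathsf T_n\,dx\rightharpoonup\mathsf A\nu$ as measures, where $\theta\,\mathrm{Id}\leq\mathsf A\leq\mathrm{Id}$.

For small dyadic $s$, take a smooth partition of unity $(\chi_a)$ on $\overline{B_4}$, subordinate to balls $B^a$ of radius $s$ with bounded overlap, such that $|\nabla\chi_a|\leq C/s$. By doubling, the $\nu_n$-averages of $f_n$ on $B^a$ are bounded in $n$. By a diagonal argument we may assume that they converge, for all $s$ and $a$, to numbers $c_a$. Put $f^s=\sum_ac_a\chi_a$. Lemma~\ref{poincare} on balls of radius comparable to $s$ gives
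\begin{equation}\label{approx}
\limsup_n\|f_n-f^s\|_{L^2(B_4,\nu_n)}\leq Cs,\qquad\|\nabla f^s\|_{L^2(B_4,\nu)}\leq C .
\end{equation}
For $X\in C_c^\infty(B_4;\R^N)$, we have $\int f_n\mathsf T_n:DX\to0$. As $\mathsf T_n$ is divergence free,
\[
\Big|\int\mathsf A\nabla f^s\cdot X\,d\nu\Big|=\lim_n\Big|\int f^s\,\mathsf T_n:DX\Big|\leq Cs\|DX\|_\infty .
\]
Thus $\mathsf A\nabla f^s$, and hence $\nabla f^s$, tends to zero weakly in $L^2(B_4,\nu)$ as $s\to0$.

By Mazur's lemma, for each $s$ there is a finite convex combination $g$ of the functions $f^{s'}$, $s'\leq s$, with $\|\nabla g\|_{L^2(B_4,\nu)}\leq s$. Since $g$ is smooth, Lemma~\ref{poincare} gives $\limsup_n\Var_{\nu_n}(g;B_1)\leq Cs^2$. The first inequality in \eqref{approx} also holds for $g$. Therefore $1\leq Cs^2$, which is false for small $s$.
\end{proof}

\end{document}
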